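# Harmonic maps near stable maps: arbitrary Hadamard targets, an escape criterion, and Θ-positivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Riestenberg and Smillie proved that a stable coarse Lipschitz map, from a complete manifold with Ricci curvature bounded below to a proper Hadamard space, lies at bounded distance from a harmonic map. We remove properness, bound the distance polynomially, and remove cocompactness from their uniqueness theorem. We then show that stability is equivalent to an escape property of Brownian paths that involves no rate. This gives harmonic maps near quasi-isometric embeddings, from a large class of domains, into hyperbolic Hadamard spaces and higher rank symmetric spaces. In particular, the higher rank Schoen conjecture holds for every simple Lie group with a Θ-positive structure.

## 1. Introduction

Throughout, $X$ is a complete, connected, non-compact Riemannian $n$-manifold with $\mathrm{Ric}\ge -K$. We write $Z_t$ for Brownian motion on $X$, with generator $\Delta$, and $P_t$ for the heat semigroup. A Hadamard space is a complete CAT(0) space, and harmonic means locally energy minimizing in the sense of [KS]. All maps are Borel.

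A map $f:X\to Y$ is *$L$-coarse Lipschitz*, where $L\ge1$, if $d(f(x),f(z))\le L(d(x,z)+1)$. Put $u_y=d(y,f(\cdot))$. Following [RS], such a map is *stable at time $T$* if
$$P_Tu_y\ge u_y+1\qquad\text{for all }y\in Y.$$
It is then stable at every multiple of $T$, so we may take $T\ge 1$.

### Previous results

The best general existence theorem I know is that of Riestenberg and Smillie [RS]. If $Y$ is a **proper** Hadamard space, every stable map is at bounded distance from a harmonic map. Their bound is not explicit. They prove uniqueness when $X$ is **cocompact** and $Y$ is a symmetric space.

In negative curvature, Markovic [Ma] proved the Schoen conjecture. Benoist and Hulin treated quasi-isometric and coarse embeddings between pinched Hadamard manifolds [BH1, BH2], and certain quotient domains [BH3]; see also Tošić [To]. Sidler and Wenger [SW] treated quasi-isometric embeddings of pinched Hadamard manifolds into locally compact Gromov hyperbolic Hadamard spaces.

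In higher rank, [RS] prove stability for $\Theta$-quasi-isometric embeddings of rank one symmetric spaces, for $\Theta$ acute (see below). They assume that every limiting boundary map is transverse to any given flag at all but finitely many points. They verify this for positive maps in the cases $\mathrm{PGL}_d(\mathbb R)$, using [SSS], and $\mathrm{SO}_0(2,m)$. They ask whether it holds for all $\Theta$-positive structures.

### New results

**Theorem A.** *Let $Y$ be any Hadamard space. Let $f:X\to Y$ be $L$-coarse Lipschitz and stable at time $T\ge1$. Then there is a Lipschitz harmonic map $h:X\to Y$ with*
$$\sup_X d(f,h)\le C(n,K)\,L^3T^5 .$$
*If $Y$ is a symmetric space of non-compact type, $h$ is the only harmonic map at bounded distance from $f$.*

Uniqueness fails for general targets, for example $\mathbb H^2\times[0,1]$ [SW].

**Theorem B.** *For a coarse Lipschitz map $f$ from $X$ to any metric space, the following are equivalent.*

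(a) *$f$ is stable.*

(b) *There is $r$ such that, for all $x$ and $y$, some probability measure $\mu$ on $\overline B(x,r)$ satisfies $\int u_y\,d\mu\ge u_y(x)+1$, and satisfies $\int v\,d\mu\ge v(x)$ for every continuous subharmonic $v$ on $B(x,r+2)$.*

(c) *There are $c,A>0$ with $P_tu_y\ge u_y+ct-A$ for all $t$ and $y$.*

(d) *There are $T,p>0$ such that, for all $x$ and $y$,*
$$\mathbb P_x\big(u_y(Z_{kT})\ge u_y(x)+1\ \text{ for all }k=1,2,\dots\big)\ge p .$$

Condition (b) is "stability at scale $r$" in the form used in [RS, §4], so Theorem A covers that version too. The implication (b)⇒(c) answers a question in [RS, §3.1]. Condition (d) is our main tool: it asks for no rate of escape, and $p$ may be arbitrarily small.

Call $X$ *dispersive* if there are $C,\lambda>0$ with
$$\mathbb P_x(Z_t\in B(z,1))\le Ce^{-\lambda t}\qquad\text{for all }x,z,t .$$
This holds if $\inf_x\operatorname{vol}B(x,1)>0$ and the bottom $\lambda_0$ of the spectrum is positive. Indeed, for $t\ge1$ the heat kernel then satisfies
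$$p_t(x,z)\le e^{-\lambda_0(t-1)}\sqrt{p_1(x,x)p_1(z,z)}\le Ce^{-\lambda_0t}$$
by [LY]. In particular, pinched Hadamard manifolds are dispersive.

**Theorem C.** *Let $Y$ be a geodesic Gromov hyperbolic space and $f:X\to Y$ a coarse Lipschitz map. Suppose there are $C,\kappa>0$ such that the preimage of each ball of radius $s$ is covered by at most $Ce^{\kappa s}$ unit balls. Then $f$ is stable if and only if $X$ is dispersive.*

By Bishop–Gromov comparison, the covering condition holds for all quasi-isometric embeddings, and for coarse embeddings into pinched Hadamard manifolds. Thus **every quasi-isometric embedding of a dispersive manifold into a Gromov hyperbolic Hadamard space is at bounded distance from a harmonic map**. The target may be any complete $\mathbb R$-tree or infinite-dimensional hyperbolic space.

Now let $Y$ be the symmetric space of a connected semisimple group $G$ with finite centre and no compact factors. Fix a base point $o$, a closed Weyl chamber $\mathfrak a^+$ and simple roots $\Pi$. Let $\vec d$ be the $\mathfrak a^+$-valued distance. Let $\Theta\subset\Pi$ be non-empty and invariant under opposition, and put $\mathcal F=G/P_\Theta$.

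A coarse Lipschitz map $f:X\to Y$ is a *$\Theta$-quasi-isometric embedding* if, for some $M$,
$$\alpha\big(\vec d(f(x),f(z))\big)\ge d(x,z)/M-1\qquad(\alpha\in\Theta).$$
By [KLP, Theorem 1.4], $X$ is then Gromov hyperbolic, and $f$ extends continuously at infinity to a map $\partial f:\partial X\to\mathcal F$ that sends distinct points to transverse flags. Let $\Lambda$ be its image. A *blow-up* of $\Lambda$ is a Hausdorff limit of sets $g_j\Lambda$, where $g_j\in G$ and $g_jf(x_j)=o$ for some $x_j\in X$.

Let $W_\Theta$ be generated by the reflections in $\Pi\setminus\Theta$. Call $\Theta$ *acute* if any two vectors of $W_\Theta\mathfrak a^+$ have non-negative inner product. This is the non-negative separation condition of [RS]. The set $\Pi$ is always acute.

**Theorem D.** *Let $X$ be dispersive, $\Theta$ acute, and $f:X\to Y$ a $\Theta$-quasi-isometric embedding. Suppose that, for every $a\in\mathcal F$, every blow-up of $\Lambda$ contains at least one flag transverse to $a$. Then $f$ is stable, and so is at bounded distance from a unique harmonic map.*

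Thus one transverse point suffices, where [RS] need all but finitely many. For example, $f$ may be any quasi-isometry from $X$ to a Zariski dense $\Theta$-Anosov subgroup, followed by the orbit map. The blow-ups are then translates of the limit set, which is Zariski dense.

Some hypothesis on $\Lambda$ is needed. For small $\varepsilon>0$, the map $x\mapsto(x,\varepsilon d(x_0,x))$ from $\mathbb H^2$ into $\mathbb H^2\times\mathbb R\subset \mathrm{SL}_3(\mathbb R)/\mathrm{SO}(3)$ is a $\Pi$-quasi-isometric embedding. A Busemann function tends to $-\infty$ along it, so the maximum principle excludes a harmonic map at bounded distance.

**Theorem E.** *Let $G$ be simple, with a $\Theta$-positive structure in the sense of [GW].*

(i) *Let $S\subset\mathcal F$ be a compact set in which every triple of distinct points is positive. Then each flag in $\mathcal F$ is transverse to all but finitely many points of $S$.*

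(ii) *Every $\Theta$-quasi-isometric embedding $\mathbb H^2\to Y$ with positive boundary map is at bounded distance from a unique harmonic map.*

Part (i) answers the question in [RS, §7.2]. Unlike [SSS] for $\mathrm{PGL}_d(\mathbb R)$, it gives no explicit count. Part (ii) covers all split groups, all Hermitian groups of tube type, the groups $\mathrm{SO}(p,q)$ with $1<p<q$, and the exceptional family.

The Ptolemy comparison, the square-root gradient bound, the boundary hitting argument and the use of parallel sets for uniqueness come from [RS]. Proposition 6 uses asymptotic centres, an idea from fixed point theory [Ed]. The implication (d)⇒(a) is in the spirit of Kesten's theorem [Ke].

## 2. Preliminaries

In Sections 2 and 3, constants $c,C>0$ depend only on $n$, $K$ and any indicated parameters. We use Laplacian comparison in the distributional sense, and the Harnack inequality of [CY].

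Let $\tau_0=0$, and let $\tau_{j+1}$ be the first time after $\tau_j$ at which $Z$ is at distance $1$ from $Z_{\tau_j}$. For $t>0$ put $N_t=\min\{j:\tau_j\ge t\}\ge1$. Then $d(Z_0,Z_s)\le N_t$ for $s\le t$.

**Lemma 1.** *We have $\mathbb P_x(N_t>j)\le e^{Ct-2j}$. Hence, for $T\ge1$,*
$$\|N_T\|_{L^4}\le CT,\qquad \sum_j\mathbb P_x(N_T>j)^{1/4}\le CT.$$

*Proof.* On $B(x,1)$ we have $\Delta d(x,\cdot)^2\le C$, so $\mathbb P_x(\tau_1\le t)\le Ct$. Thus $\mathbb E_xe^{-s\tau_1}\le C/s\le e^{-2}$ for some $s=s(n,K)$. The strong Markov property gives $\mathbb P_x(\tau_j<t)\le e^{st-2j}$. ∎

**Lemma 2.** *Given $r,\varepsilon>0$, there are $p,t_0>0$ with the following property. If $d(x,z)\le r$, then with $\mathbb P_x$-probability at least $p$, the path hits $\overline B(z,\varepsilon)$ by time $t_0$ and before leaving $B(z,r+1)$. Consequently, the mean exit time from a ball of radius $r$ is at most $C_r$.*

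*Proof.* For large $a=a(n,K,\varepsilon)$, the function $\psi=e^{-a\,d(z,\cdot)}$ satisfies $\Delta\psi\ge\psi$ outside $\overline B(z,\varepsilon)$. Stop the submartingale $e^{-t}\psi(Z_t)$ at the hitting time, the exit time or $t_0=a(r+1)$, whichever comes first. This gives
$$e^{-ar}\le\mathbb P_x(\text{hit})+e^{-a(r+1)}.$$
For the last claim, apply this repeatedly with a unit ball centred at distance $r+2$ from the centre of the given ball. ∎

**Lemma 3.** *Let $r\ge1$, and let $w\ge0$ be continuous and superharmonic on $B(z,r+3)$. Then*
$$(-\Delta w)(B(z,r))\le C_r\,w(z)\operatorname{vol}B(z,1).$$

*Proof.* Let $\mathcal G$ be the Green function of $B(z,r+3)$ with pole $z$. Since $w(z)\ge\int \mathcal G\,d(-\Delta w)$, it suffices to show $\mathcal G\ge c_r/\operatorname{vol}B(z,1)$ on $B(z,r)$.

Let $\chi$ be a smooth non-increasing function of $d(z,\cdot)$, equal to $1$ on $B(z,1/4)$ and to $0$ outside $B(z,1/2)$. Then $-\Delta\chi\le C$ and $1=\int \mathcal G\,d(-\Delta\chi)$. So $\mathcal G(q)\ge c/\operatorname{vol}B(z,1)$ at some $q$ with $1/4\le d(z,q)\le1/2$.

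Harnack's inequality extends this bound to $\overline B(q,1/8)$. Lemma 2 and the superharmonicity of $\mathcal G$ extend it to $B(z,r)$. ∎

The following facts hold for every Hadamard target.

* **(H1)** On a relatively compact smooth open set, the Dirichlet problem with Lipschitz data has a unique solution. It is locally Lipschitz inside and continuous up to the boundary [KS, Theorems 2.2 and 2.4.6], [Se].
* **(H2)** If $g,h$ are harmonic and $y\in Y$, then $d(y,h)$ and $d(g,h)^2$ are subharmonic. Moreover $\Delta d(y,h)^2\ge2e_h$, where $e_h$ is the energy density. See [EF, Lemma 10.2], [KS, §2.4] and [ZZZ, Lemma 2.5].
* **(H3)** If $h$ is harmonic on $B(z,5)$, its pointwise Lipschitz constant satisfies
$$\sup_{B(z,1)}(\operatorname{Lip}h)^2\le \frac{C}{\operatorname{vol}B(z,2)}\int_{B(z,2)}e_h$$
[ZZZ, Theorem 1.4 and the remark after it].

**Lemma 4.** *If $h$ is harmonic on $B(z,5)$ and $d(y,h)\le R$ there, then on $B(z,1)$*
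$$(\operatorname{Lip}h)^2\le C\big(R^2-d(y,h(z))^2\big).$$

*Proof.* Apply Lemma 3 with $r=2$ to $w=R^2-d(y,h)^2$, and use (H2) and (H3). ∎

## 3. Existence

We first smooth $f$. Take a maximal $1$-separated set $\{x_j\}$, and normalize the functions $(2-d(x_j,\cdot))^+$ to a partition of unity $\{\phi_j\}$. It is uniformly Lipschitz and has bounded multiplicity.

Let $f_1(x)$ be the barycentre of the points $f(x_j)$ with weights $\phi_j(x)$. The barycentre is $1$-Lipschitz for the Wasserstein distance $W_1$ [St, Theorem 6.3]. So $f_1$ is Lipschitz and $d(f,f_1)\le3L$.

Call a relatively compact smooth open set $\Omega$ *admissible* if each point outside $\Omega$ is within distance $2$ of some $q$ with $\overline B(q,1)\cap\Omega=\emptyset$. There is an exhaustion by admissible sets. Indeed, put $\rho_i=d(\cdot,X\setminus B(x_0,i))$ and choose a smooth $\Omega_i$ with $\{\rho_i\ge2\}\subset\Omega_i\subset\{\rho_i>1\}$. After passing to a subsequence, $\overline\Omega_i\subset\Omega_{i+1}$.

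**Proposition 5.** *Let $f$ be as in Theorem A and let $\Omega$ be admissible. Let $h$ be continuous, harmonic on $\Omega$ and equal to $f_1$ outside $\Omega$. Then $D:=\sup d(f,h)\le CL^3T^5$.*

*Proof.* We may assume $D\ge C_0LT$, with $C_0=C_0(n,K)$ large. Put
$$\delta=D-d(f,h)\ge0,\qquad \Omega'=\{z:d(z,X\setminus\Omega)>5\}.$$

*Step 1: near the boundary.* We claim that
$$\delta\ge cD\quad\text{outside }\Omega'.\tag{1}$$
Outside $\Omega$ we have $\delta\ge D-3L$. For $z\in\Omega\setminus\Omega'$, choose $q$ with $d(z,q)\le7$ and $\overline B(q,1)\cap\Omega=\emptyset$. Let $\sigma$ be the exit time from $\Omega\cap B(q,8)$. By Lemma 2, $\mathbb P_z(Z_\sigma\in\partial\Omega)\ge p$. Subharmonicity gives
$$d(f(z),h(z))\le\mathbb E_z\,d(f(z),h(Z_\sigma))\le16L+3L+(1-p)D,$$
which proves (1).

*Step 2: the interior gradient.* For $z\in\Omega'$, apply Lemma 4 with $y=f(z)$ and $R=D+6L$. It gives
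$$d(h(z),h(z'))\le C\sqrt{D(L+\delta(z))}\qquad\text{if }d(z,z')\le1.\tag{2}$$

*Step 3: Brownian motion from an almost maximal point.* Choose $x$ with $\delta(x)\le1/2$, so that $x\in\Omega'$. Put $D_0=d(f(x),h(x))$ and start $Z$ at $x$. Let $\tau$ be the minimum of $T$ and the exit time from $\Omega'$, and put $N=N_T$.

For every stopping time $\sigma\le\tau$,
$$D_0\le\mathbb E\,d(f(x),h(Z_\sigma))\le2L\,\mathbb EN+D-\mathbb E\,\delta(Z_\sigma).$$
With Lemma 1 and (1), this yields
$$\mathbb E\,\delta(Z_\sigma)\le CLT,\qquad\mathbb P(\tau<T)\le CLT/D.\tag{3}$$

Put $A=d(f(x),f(Z_\tau))\le2LN$ and $A'=d(h(x),h(Z_\tau))$. By (2),
$$A'\le C\sqrt D\sum_j\mathbf 1_{\{N>j\}}\big(L+\delta(Z_{\tau_j\wedge\tau})\big)^{1/2}.$$
Hölder's inequality with exponents $4,4,2$, together with (3) and Lemma 1, gives
$$\mathbb E[AA']\le CL\sqrt D\sum_j\|N\|_{L^4}\,\mathbb P(N>j)^{1/4}(LT)^{1/2}\le C\sqrt D\,L^{3/2}T^{5/2}.\tag{4}$$

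*Step 4: the Ptolemy inequality.* Put
$$F=d(h(x),f(Z_\tau)),\quad F'=d(f(x),h(Z_\tau)),\quad D'=d(f(Z_\tau),h(Z_\tau)).$$
In a CAT(0) space, $FF'\le D_0D'+AA'$. Also $|F-D_0|\le A$ and $|F'-D_0|\le A'$. Therefore
$$D_0(F+F'-D_0-D')\le AA'-(F-D_0)(F'-D_0)\le2AA'.\tag{5}$$

We have $\mathbb EF'\ge D_0$ and $D'\le D_0+1/2$. Stability with $y=h(x)$, followed by Cauchy–Schwarz and (3), gives
$$\mathbb EF\ge D_0+1-3L\,\mathbb E[N\mathbf 1_{\{\tau<T\}}]\ge D_0+1-C(LT)^{3/2}D^{-1/2}.$$
Take expectations in (5) and use (4). The result is $\tfrac12\le CL^{3/2}T^{5/2}D^{-1/2}$. ∎

If $Y$ is not proper, Arzelà–Ascoli does not apply to these Dirichlet solutions. We use them instead to construct new boundary data, whose solutions form a Cauchy sequence.

**Proposition 6.** *Let $Y$ be a Hadamard space and $f:X\to Y$ a locally bounded map. Let $\Omega_1\Subset\Omega_2\Subset\cdots$ be a smooth exhaustion, and let $h_i:\Omega_i\to Y$ be harmonic with $d(h_i,f)\le R$. Then there is a harmonic map $h:X\to Y$ with $d(h,f)\le2R$.*

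*Proof.* Fix a non-principal ultrafilter $\omega$. The ultrapower $Y^\omega$ is a Hadamard space that contains $Y$ as a closed convex subset. The nearest point projection $\pi:Y^\omega\to Y$ is $1$-Lipschitz, and [BrH, II.2.4] gives
$$d(w,y)^2\ge d(w,\pi w)^2+d(\pi w,y)^2\qquad(w\in Y^\omega,\ y\in Y).\tag{6}$$

By Lemma 4, on each bounded set the $h_i$ are eventually uniformly Lipschitz. So $H=(h_i)_i:X\to Y^\omega$ is Lipschitz on bounded sets, and $d(H,f)\le R$. Put
$$\bar H=\pi\circ H,\qquad q=d(H,\bar H)^2\le R^2.$$
Let $g_j:\overline\Omega_j\to Y$ be the harmonic map with boundary values $\bar H$. Let $k_j$ be the harmonic function on $\Omega_j$ with boundary values $q$.

By equicontinuity, $d(H,g_j)^2$ is the uniform limit along $\omega$ of the subharmonic functions $d(h_i,g_j)^2$. It is therefore subharmonic, and it equals $q$ on $\partial\Omega_j$. With (6), this gives
$$q+d(\bar H,g_j)^2\le d(H,g_j)^2\le k_j\le R^2\quad\text{on }\overline\Omega_j.\tag{7}$$

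Let $m>j$. On $\partial\Omega_j$, inequality (7) for the index $m$ gives
$$d(g_j,g_m)^2=d(\bar H,g_m)^2\le k_m-q=k_m-k_j .$$
The left side is subharmonic and the right side is harmonic. Hence
$$d(g_j,g_m)^2\le k_m-k_j\quad\text{on all of }\Omega_j.$$

In particular, the bounded sequence $k_j$ is increasing, so it converges locally uniformly. Thus $g_j$ is locally uniformly Cauchy. Its limit $h:X\to Y$ satisfies $d(h,H)\le R$ by (7), so $d(h,f)\le2R$.

By Lemma 4, $h$ is locally Lipschitz. Fix $l$, and let $h'$ be the harmonic extension of $h|_{\partial\Omega_l}$. By (H2),
$$\sup_{\Omega_l}d(g_j,h')\le\sup_{\partial\Omega_l}d(g_j,h)\to0.$$
So $h=h'$ on $\Omega_l$, and $h$ is harmonic. ∎

Propositions 5 and 6 prove existence and the distance bound in Theorem A. The map $h$ is coarse Lipschitz, hence Lipschitz by Lemma 4.

## 4. Proof of Theorem B

From now on constants may depend on the given data, but never on $x$ or $y$. Write $u=u_y$. We use only that these functions are uniformly coarse Lipschitz. By Lemma 1, $|P_tu-u|\le C(1+t)$.

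**(a)⇔(c).** One direction is immediate. For the other, iterate $P_T$ and use the bound above on the remaining time interval. Condition (c) shows that stability is unchanged by bounded perturbations of $f$.

**(a)⇒(b).** Let $\mu$ be the law of $Z$ stopped at time $2T$ or on leaving $B(x,r)$. Then
$$\int u\,d\mu\ge u(x)+2-3L\,\mathbb E_x[N_{2T}\mathbf 1_{\{N_{2T}\ge r\}}].$$
By Lemma 1, the subtracted term is at most $1$ for large $r$.

**(b)⇒(c).** For $0<\lambda\le1$ put $v=\int_0^\infty\lambda e^{-\lambda t}P_tu\,dt$. This function is continuous. With constants independent of $\lambda$,
$$|v-u|\le C/\lambda,\qquad\Delta v=\lambda(v-u),\qquad|\Delta v|\le C.$$
Let $m=\inf(v-u)$, and choose $x$ with $v(x)-u(x)\le m+1/2$. Then
$$v-v(x)\ge u-u(x)-1/2\quad\text{on }X.\tag{8}$$

On $B(x,2r+4)$, inequality (8) gives $v-v(x)\ge-C$. By the exit time bound of Lemma 2, $v$ differs from a harmonic function on this ball by at most $C$. Harnack's inequality now gives $v-v(x)\le C$ on $B=B(x,r+2)$. Hence $\Delta v\le\beta:=\lambda(m+C_1)^+$ on $B$.

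Let $w$ be the mean exit time from $B$, so that $\Delta w=-1$ and $0\le w\le C$. Then $v+\beta w$ is superharmonic on $B$. Integrating against the measure in (b) and using (8), we get
$$1/2\le\int v\,d\mu-v(x)\le C\lambda(m+C_1)^+.$$
For a small $\lambda$ independent of $y$, this forces $m\ge1$. Then
$$P_tv-v=\int_0^t\lambda P_s(v-u)\,ds\ge\lambda t,$$
and (c) follows from $|v-u|\le C/\lambda$.

**(a)⇒(d).** The increment $\xi=u(Z_T)-u(x)$ has mean at least $1$, and $|\xi|\le2LN_T$. By Lemma 1, for a small fixed $\theta>0$,
$$\mathbb E_xe^{-\theta\xi}\le1-\theta+C\theta^2\le e^{-\theta/2}.$$
Put $c=1/(4T)$. The Markov property gives $\mathbb E_xe^{-\theta(u(Z_t)-u(x))}\le Ce^{-2\theta ct}$. Therefore
$$\mathbb P_x\big(u(Z_t)-u(x)\le ct-s\big)\le Ce^{-\theta(ct+s)}\qquad(t\ge0,\ s\in\mathbb R).\tag{9}$$
Take $s=-1$ and sum over $t=T',2T',\dots$ with $T'$ large. This gives (d) with $p=1/2$.

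**(d)⇒(a).** Put $S_k=u(Z_{kT})-u(x)$. Call $k$ *good* if $S_j\ge S_k+1$ for all $j>k$. Given the past, each time is good with probability at least $p$. If $G_m$ is the number of good times in $\{0,\dots,m-1\}$, then
$$S_m\ge\min_{k\le m}S_k+G_m,\qquad\mathbb E_xG_m\ge pm.$$

Let $J$ be the total number of $k\ge1$ with $S_k<\min_{i<k}S_i$. No such record occurs after a good time. So the strong Markov property gives $\mathbb P_x(J\ge j)\le(1-p)^j$, and $\mathbb E_xJ^2\le2/p^2$.

Put $Q_m=\max_{k<m}|S_{k+1}-S_k|$. Bounding the maximum of the squares by their sum gives $\mathbb E_xQ_m^2\le Cm$. Each record lowers the minimum by at most $Q_m$, so $\min_{k\le m}S_k\ge-JQ_m$. By Cauchy–Schwarz,
$$\mathbb E_xS_m\ge pm-C\sqrt m .$$
This is at least $1$ for large $m$, uniformly in $x$ and $y$. ∎

## 5. Uniqueness

Let $Y$ be symmetric of non-compact type. Let $h_0,h_1$ be harmonic maps at bounded distance from the stable map $f$. Both are smooth and Lipschitz, and $h_0$ satisfies (b) for some $r$.

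Put $\rho=d(h_0,h_1)$ and suppose that $D=\sup\rho>0$. We show that $h_0$ maps some $r$-balls almost into a parallel set, which contradicts (b).

For $y\in Y$, let $\mathfrak g=\mathfrak k_y\oplus\mathfrak p_y$ be the Cartan decomposition. Let $|\cdot|_y$ be the associated norm, scaled on each simple factor to agree with the metric on $\mathfrak p_y\cong T_yY$. Define $V:X\to\mathfrak g$ by
$$V(z)\in\mathfrak p_{h_0(z)},\qquad \exp(V(z))\,h_0(z)=h_1(z).$$
It is a smooth equivariant function of the pair $(h_0,h_1)$, so $|dV|_{h_0}$ is bounded. We claim that
$$|dV|_{h_0}^2\le C\,\Delta\rho^2.\tag{10}$$

Fix $z$ and a unit vector $e\in T_zX$, and put $v=V(z)$. Varying the geodesic from $h_0$ to $h_1$ in the direction $e$ gives a Jacobi field. In a parallel frame it is a map $J:[0,1]\to\mathfrak p_{h_0(z)}$ with $J''=\mathrm{ad}_v^2J$. We have the orthogonal decomposition
$$dV(e)=J'(0)+[J(0),v].$$

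Put $E=|J'|^2+|\mathrm{ad}_vJ|^2$. Then $|dV(e)|^2=E(0)$, and $|E'|\le2\|\mathrm{ad}_v\|E\le CE$. By the second variation formula, the Hessian of $d^2$ on $Y\times Y$ in the direction $(dh_0(e),dh_1(e))$ is $2\int_0^1E\ge cE(0)$. Since $(h_0,h_1)$ is harmonic, summing over an orthonormal basis proves (10).

Choose $x_j$ with $\rho(x_j)\to D$. For each $j$, translate both maps by an element of $G$ taking $h_0(x_j)$ to $o$. Write $h_{0,j}$ and $V_j$ for the translated objects. On $B_j=B(x_j,r+1)$, the map $h_{0,j}$ takes values in a fixed compact set, so all the norms involved are uniformly comparable to $|\cdot|_o$.

Apply Lemma 3 to $D^2-\rho^2$. With (10), it shows that the mean of $|dV_j|_o^2$ over $B_j$ tends to $0$. By Buser's Poincaré inequality [Bu], the mean square oscillation of $V_j$ on $B_j$ tends to $0$. The uniform gradient bound and Bishop–Gromov comparison then show that the oscillation on $\overline B(x_j,r)$ tends to $0$. So, along a subsequence,
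$$\sup_{\overline B(x_j,r)}|V_j-v|_o\to0\quad\text{for some }v\in\mathfrak p_o\text{ with }|v|_o=D.$$

Put $\ell=r\sup\operatorname{Lip}h_0$, $s=\ell^2+1$ and $y^\pm=\exp(\pm sv/D)\,o$. Take the measure in (b) for $h_{0,j}$, $x_j$ and $y^+$. Since $d(y^-,h_{0,j})$ is subharmonic, there is $z_j\in\overline B(x_j,r)$ such that $q_j=h_{0,j}(z_j)$ satisfies
$$d(y^+,q_j)+d(y^-,q_j)\ge2s+1 .$$

A subsequential limit $q$ of the $q_j$ satisfies $d(o,q)\le\ell$ and $v\in\mathfrak p_q$. So $\exp(tv)o$ and $\exp(tv)q$ are parallel geodesics, and they bound a flat strip. In that strip,
$$d(y^+,q)+d(y^-,q)\le2\sqrt{s^2+\ell^2}<2s+1.$$
This contradiction completes the proof of Theorem A. ∎

## 6. Proof of Theorem C

Suppose $f$ is stable. Then (9), with $y=f(z)$ and $s=-2L$, shows that $X$ is dispersive.

Conversely, let $X$ be dispersive with exponent $\lambda$. Let $Y$ be $\delta$-hyperbolic in the sense of Gromov products. Iterating the defining inequality gives
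$$(p_0|p_m)_o\ge\min_i\,(p_i|p_{i+1})_o-\delta\lceil\log_2m\rceil.\tag{11}$$

Fix $x$ and $y$. Put $o=f(x)$, and let $\gamma$ be a unit speed geodesic from $o$ to $y$. For $w\in Y$ put $\pi(w)=(y|w)_o$ and $H(w)=(o|y)_w$. Then
$$d(o,w)=H(w)+\pi(w),\qquad d(y,w)-d(y,o)=H(w)-\pi(w).$$
Hyperbolicity gives $(w|\gamma(\pi(w)))_o\ge\pi(w)-\delta$. Hence $d(w,\gamma(\pi(w)))\le H(w)+2\delta$.

Put $a=\lambda/(2\kappa)$ and $w_k=f(Z_k)$. The set $\{w:d(o,w)\le k^2,\ H(w)\le ak\}$ is covered by $k^2+1$ balls of radius $ak+2\delta+1$. So $w_k$ lies in this set with probability at most $Ck^2e^{-\lambda k/2}$.

Combining this with Lemma 1, we find $k_0$, independent of $x$ and $y$, such that with probability at least $1/2$,
$$d(o,w_k)\le k^2,\qquad d(w_k,w_{k+1})\le ak/2,\qquad H(w_k)\ge ak\qquad\text{for all }k\ge k_0.$$
Enlarge $k_0$ so that $ak/2>\delta\lceil\log_2(k+1)\rceil$ for $k\ge k_0$, and work on this event.

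Fix $k\ge k_0$, and let $j$ minimize $\pi(w_j)$ over $[k,2k]$. For $l$ in this interval,
$$(w_l|w_{l+1})_o\ge d(o,w_l)-d(w_l,w_{l+1})\ge\pi(w_j)+ak/2 .$$
For $i\in[k,2k]$, apply (11) to the chain $y,w_i,\dots,w_j$. This gives
$$\pi(w_j)\ge\min\{\pi(w_i),\ \pi(w_j)+ak/2\}-\delta\lceil\log_2(k+1)\rceil.$$
By the choice of $k_0$, the minimum must be $\pi(w_i)$. So $\pi(w_i)$ varies by at most $\delta\lceil\log_2(k+1)\rceil$ on $[k,2k]$.

Summing over dyadic intervals gives $\pi(w_k)\le k_0^2+C\log^2(k+1)$. Therefore
$$d(y,w_k)-d(y,o)\ge ak-k_0^2-C\log^2(k+1).$$
This is at least $1$ for all $k$ beyond a uniform threshold. So (d) holds, and $f$ is stable. ∎

## 7. Proof of Theorem D

We view flags as simplices of the Tits building $\partial Y$. A point $\xi\in\partial Y$ is *$\Theta$-regular* if every root in $\Theta$ is positive on its type. It then determines a flag $\mathrm{pr}(\xi)\in\mathcal F$, which depends continuously on $\xi$. Write $\mathrm{pr}(y,y')$ for the flag of the ray from $y$ through $y'$, when that ray is $\Theta$-regular. Let $b_\eta$ be a Busemann function of $\eta\in\partial Y$.

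**Lemma 7.** *Let $\Theta$ be acute, and let $\eta$ lie in a closed chamber with face $a\in\mathcal F$. If $\xi$ is $\Theta$-regular and $\mathrm{pr}(\xi)$ is transverse to $a$, then $b_\eta\to+\infty$ along every ray to $\xi$.*

*Proof.* Choose a maximal flat whose boundary contains that chamber and $\xi$. Identify it with $\mathfrak a$ so that $\xi\in\mathfrak a^+$. In this apartment $a$ is opposite to $\mathrm{pr}(\xi)$, so $-\eta\in W_\Theta\mathfrak a^+$.

By acuteness, the non-zero functional $\langle-\eta,\cdot\rangle$ is non-negative on $W_\Theta\mathfrak a^+$. The point $\xi$ is interior to that cone, so $\langle-\eta,\xi\rangle>0$. This number is the asymptotic slope of $b_\eta$ towards $\xi$. ∎

**Step 1: flags move slowly far away.** Fix a $G$-equivariant family $(d^{\mathcal F}_y)_{y\in Y}$ of Riemannian distances on $\mathcal F$. Put $m(y')=\min_{\alpha\in\Theta}\alpha(\vec d(y,y'))$, a Lipschitz function of $y'$. Where $m>0$, the map $y'\mapsto\mathrm{pr}(y,y')$ has differential of norm at most $C/\sinh m(y')$. This is the polar coordinate formula for the metric of $Y$; see [RS, §6.2].

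Put $\varphi_x(w)=\mathrm{pr}(f(x),f(w))$. When $d(x,w)$ exceeds a uniform constant, we obtain
$$d^{\mathcal F}_{f(x)}(\varphi_x(w),\varphi_x(w'))\le Ce^{-d(x,w)/M}\qquad\text{if }d(w,w')\le1.\tag{12}$$
If such a $w$ lies on a ray from $x$ to $\zeta\in\partial X$, summing along the ray gives
$$d^{\mathcal F}_{f(x)}(\varphi_x(w),\partial f(\zeta))\le Ce^{-d(x,w)/M}.\tag{13}$$

**Step 2: the same holds along Brownian paths.** Suppose $d(x,z)$ is large. We claim that, with $\mathbb P_z$-probability at least $1/2$, for all $t\ge0$,
$$d(x,Z_t)\ge d(x,z)-C,\qquad d^{\mathcal F}_{f(x)}(\varphi_x(Z_t),\varphi_x(z))\le Ce^{-d(x,z)/M}.\tag{14}$$

Since $X$ is hyperbolic and dispersive, its identity map is stable by Theorem C. Let $n_k$ be the value of $N_1$ for the path shifted by time $k$. By (9) for $u=d(x,\cdot)$ and by Lemma 1, there are $c,A>0$ such that, with probability at least $1/2$,
$$d(x,Z_k)\ge d(x,z)+ck-A,\qquad n_k\le ck/2+A\qquad\text{for all }k\ge0.$$

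For $t\in[k,k+1]$, the point $Z_t$ is joined to $Z_k$ by at most $n_k$ steps of length at most $1$. All points of this chain are at distance at least $d(x,z)+ck/2-2A$ from $x$. Summing (12) over these steps and over $k$ proves (14).

**Step 3: a favourable direction.** We claim that there is $\varepsilon>0$ with the following property. For all $x\in X$ and $\eta\in\partial Y$, there is $\zeta\in\partial X$ such that
$$d(x,w)\ge1/\varepsilon\ \text{ and }\ d^{\mathcal F}_{f(x)}(\varphi_x(w),\partial f(\zeta))\le\varepsilon\quad\Longrightarrow\quad b_\eta(f(w))\ge b_\eta(f(x))+1.\tag{15}$$

Suppose not, and let $(x_j,\eta_j)$ be a counterexample for $\varepsilon=1/j$. Choose $g_j\in G$ with $g_jf(x_j)=o$. Along a subsequence, $g_j\Lambda\to\Lambda_\infty$ and $g_j\eta_j\to\eta$.

Let $a\in\mathcal F$ be a face of a closed chamber containing $\eta$. By hypothesis, some $a'\in\Lambda_\infty$ is transverse to $a$. Choose $\zeta_j$ with $g_j\partial f(\zeta_j)\to a'$, and choose $w_j$ violating (15) for $\zeta_j$.

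Along a further subsequence, $y_j=g_jf(w_j)$ converges to some $\xi\in\partial Y$. For $\alpha\in\Theta$ we have
$$\liminf_j\frac{\alpha(\vec d(o,y_j))}{d(o,y_j)}\ge\frac1{LM}.$$
So $\xi$ is $\Theta$-regular, and $\mathrm{pr}(\xi)=a'$.

Normalize Busemann functions to vanish at $o$. By Lemma 7, $b_\eta>1$ at some point of the ray $[o,\xi)$. For large $j$, it follows that $b_{g_j\eta_j}>1$ at some point of $[o,y_j]$. Convexity gives $b_{g_j\eta_j}(y_j)>1$, contradicting the choice of $w_j$.

**Step 4: escape.** Given $x$ and $y$, let $\eta$ be the endpoint of a ray from $f(x)$ through $y$. Then, for all $w$,
$$u_y(w)-u_y(x)\ge b_\eta(f(w))-b_\eta(f(x)).$$
Take $\zeta$ from Step 3. Let $z_0$ lie on a ray from $x$ to $\zeta$, at a distance $R$ from $x$ that is large and independent of $x$ and $y$.

By Lemma 2, there are uniform $p,T>0$ such that the path from $x$ hits $\overline B(z_0,1)$ by time $T$ with probability at least $p$. Apply (14) at the hitting time, and then (12) and (13). With probability at least $p/2$, the point $w=Z_t$ satisfies both conditions on the left of (15) for every $t\ge T$.

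So (d) holds. Theorems B and A finish the proof. ∎

## 8. Proof of Theorem E

We use the following facts from [GLW, §§1 and 2.3].

* For transverse $a,b\in\mathcal F$, the *diamonds with extremities $a,b$* are certain connected components of the open set of flags transverse to both $a$ and $b$. The family of diamonds is $G$-invariant.
* A triple $(a,z,b)$ is positive exactly when $z$ lies in such a diamond. This does not depend on the order of the triple.
* Each diamond $U$ has an opposite diamond $U^*$ with the same extremities. Every point of $U$ is transverse to every point of $U^*$.

The group $G$ is transitive on transverse pairs. So the first two facts show that a pairwise transverse limit of positive triples is positive.

**Lemma 8.** *Let $U$ be a diamond with extremities $a,b$. Let $e\in\mathcal F$ lie in an apartment containing $a$ and $b$. Then $e$ is transverse to every point of $U$.*

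*Proof.* Let $e^-$ be opposite to $e$ in this apartment. The flags transverse to $e^-$ are dense, so $U^*$ contains one, say $z^*$.

Let $g_t$ be a one-parameter group of transvections of the corresponding flat, translating towards an interior point of $e$. It is connected and fixes $a$ and $b$, so it preserves $U^*$. Since $z^*$ is transverse to $e^-$, we have $g_tz^*\to e$. Hence $e\in\overline{U^*}$.

We can therefore choose $\gamma_j\to1$ in $G$ with $\gamma_je\in U^*$. If $z\in U$, then $\gamma_jz\in U$ for large $j$. So $\gamma_jz$ is transverse to $\gamma_je$, and $z$ is transverse to $e$. ∎

**Proof of (i).** Suppose that distinct points $z_j\in S$ are all non-transverse to a flag $e$. We may assume $z_j\to a\in S$. Fix $b\in S\setminus\{a\}$. After discarding finitely many terms, each $z_j$ lies in a diamond $U_j$ with extremities $a,b$.

Choose an apartment $\mathcal A$ containing $a$ and $e$, and let $b'$ be opposite to $a$ in $\mathcal A$. The unipotent radical of the stabilizer of $a$ is connected, and it acts transitively on the flags transverse to $a$. Choose a path $(\nu_s)_{s\in[0,1]}$ in it with $\nu_0=1$ and $\nu_1b'=b$.

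Every $\nu_sz_j$ is transverse to $a$. Moreover $\nu_sz_j\to a$ uniformly in $s$. So, for large $j$, the whole path $s\mapsto\nu_sz_j$ is also transverse to $b$. Hence $\nu_1z_j\in U_j$.

The apartment $\nu_1\mathcal A$ contains $a$, $b$ and $\nu_1e$. By Lemma 8, $\nu_1z_j$ is transverse to $\nu_1e$. So $z_j$ is transverse to $e$, a contradiction. ∎

**Proof of (ii).** We check the hypotheses of Theorem D. The plane $\mathbb H^2$ is dispersive.

By the classification in [GW], there are two cases. Either $G$ is split and $\Theta=\Pi$, or the restricted root system has type $B$, $C$ or $F_4$ and $\Theta$ is the set of long simple roots. In the first case $\Theta$ is acute.

In the second case, each reflection in a short simple root permutes the positive long roots. So $W_\Theta\mathfrak a^+$ lies in a Weyl chamber of the subsystem of long roots. This subsystem has full rank, so any two vectors of its chamber have non-negative inner product. Thus $\Theta$ is again acute.

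By the smoothing in Section 3, we may assume that $f$ is Lipschitz; this does not change $\partial f$. Let $\Lambda_\infty=\lim g_j\Lambda$ be a blow-up, with $g_jf(x_j)=o$. Choose isometries $\gamma_j$ of $\mathbb H^2$ with $\gamma_jx_0=x_j$.

A subsequence of $g_j\circ f\circ\gamma_j$ converges locally uniformly to a $\Theta$-quasi-isometric embedding $f_\infty$ with the same constants. By (13), the boundary maps converge uniformly. So $\Lambda_\infty=\partial f_\infty(\partial\mathbb H^2)$, which is compact and infinite.

Each triple of distinct points of $\Lambda_\infty$ is a pairwise transverse limit of positive triples, hence is positive. By (i), $\Lambda_\infty$ contains a flag transverse to any given flag. Theorem D applies. ∎
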